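\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\PV}{\operatorname{PV}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}

\begin{document}

\title[Neckpinches, convexity and non-round points]{Neckpinches, convexity and non-round points\\ in fractional mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cinti, Sinestrari and Valdinoci showed that an embedded hypersurface moving by fractional mean curvature need not shrink to a point, even in the plane. We determine the role of convexity in this phenomenon, for all $n\ge2$ and $s\in(0,1)$. Smooth star-shaped sets arbitrarily close to convex ones can break into any number of pieces, whereas every convex body shrinks to a point. This point need not be round. For an open set of convex bodies, which in the plane contains all sufficiently eccentric ellipses, the blow-up is a slab, and we find the exact asymptotic shape. Thus the theorems of Gage--Hamilton and Huisken fail for every $s\in(0,1)$.
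\end{abstract}
\maketitle

\section{Introduction}

Fix $n\ge2$ and $s\in(0,1)$. We consider sets $E_t\subset\R^n$ whose boundary moves with inner normal speed $H_{E_t}$, where
\[
H_E(X):=\PV\int_{\R^n}\frac{\chi_{\R^n\setminus E}(Y)-\chi_E(Y)}{|X-Y|^{n+s}}\,dY
\]
is the \emph{fractional mean curvature}. This is the gradient flow of the fractional perimeter of \cite{CRS}. It has a global viscosity solution \cite{Im,CMP}, and smooth solutions exist for a short time \cite{JL1}. Throughout, $E_t$ is the viscosity solution starting from a compact set $E$, and $T=T(E)$ is its extinction time.

Under the classical mean curvature flow, convex hypersurfaces shrink to round points, by Gage--Hamilton \cite{GH} and Huisken \cite{Hu}. By Grayson \cite{Gr}, so do all embedded plane curves. Cinti, Sinestrari and Valdinoci \cite{CSV} proved that in every dimension the fractional flow can pinch a dumbbell into two parts, so that Grayson's theorem fails. It is then natural to ask how close to convex such an example can be, and what happens to convex sets.

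Convexity is preserved \cite{CNR}, and the volume preserving flow takes smooth convex sets to balls \cite{JL2}. Whether the unconstrained flow shrinks convex sets to round points was raised in \cite{CN1,JL1}. The closest result is due to Cesaroni and Novaga \cite{CN2}, who found an explicit threshold $s_*(n)\in(0,1)$. For $s>s_*$ small perturbations of a sphere shrink to round points, and for $s<s_*$ the sphere is unstable. For $s$ near $s_*$ they construct nonspherical convex self-shrinkers. These results concern nearly spherical sets. To our knowledge, it was not known whether a general convex body shrinks to a point, nor whether roundness can fail for $s$ close to $1$.

Write $X=(x,x_n)\in\R^{n-1}\times\R$. Our first result says that neckpinches occur arbitrarily close to convexity and can leave behind any prescribed pattern.

\begin{thm}\label{T1}
Let $K\subset\R^{n-1}$ be compact and nonempty, $j\in\mathbb N$ and $\eps>0$. There are a smooth convex body $G$, with inradius $1$ and curvatures bounded by an absolute constant, a smooth compact set $E$, and $R,t_*>0$ such that:
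\begin{enumerate}
\item $\partial E$ is a normal graph over $\partial G$ of $C^j$ norm at most $\eps$, the set $E$ is strictly star-shaped, and $H_E>0$ on $\partial E$;
\item $R^{-1}E_{t_*}$ contains $K\times\{0\}$, and $R^{-1}E_t$ lies in the $\eps$-neighbourhood of $K\times\{0\}$ for all $t\ge t_*$.
\end{enumerate}
If $K=-K$, one can take $E=-E$.
\end{thm}

For $K$ a pair of antipodal points we recover the theorem of \cite{CSV}. Other finite sets give as many components as we wish. On the other hand, no such example is convex.

\begin{thm}\label{T2}
Every convex body $E\subset\R^n$ shrinks to a point. More precisely,
\[
\operatorname{diam}E_t\le C(T-t)^{\frac{1-s}{2(1+s)}}\qquad\text{for }0\le t\le T,
\]
with $C$ depending on $E$ and $s$.
\end{thm}

The limit point, however, need not be round. Let $\gamma=\gamma(n,s)>0$ be the constant for which the slabs $\{|x_n|^{1+s}\le\gamma(T-t)\}$ solve the flow.

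\begin{thm}\label{T3}
Let $D\subset\{|x_n|\le1\}$ be a convex body containing $\pm e_n$, whose boundary is $C^3$ with positive curvatures near these two points. Let $D^\ell:=\{(\ell x,x_n):X\in D\}$ with $\ell$ large enough, and let $E$ be any convex body sufficiently close to $D^\ell$ in the Hausdorff distance. Then, after a rigid motion, there is a positive definite quadratic form $Q_\infty$ on $\R^{n-1}$ such that
\[
\Big\{\Big(\frac{x}{(T-t)^{1/2}},\frac{x_n}{(T-t)^{1/(1+s)}}\Big):X\in E_t\Big\}\longrightarrow\big\{|x_n|^{1+s}+Q_\infty(x)\le\gamma\big\}
\]
in the Hausdorff distance as $t\uparrow T$.
\end{thm}

In particular the ratio of diameter to width tends to infinity, and $(T-t)^{-1/(1+s)}E_t$ converges locally to a slab. Taking for $D$ the unit ball, we see that this happens to all sufficiently flat ellipsoids of revolution, even when $s>s_*$ and the sphere is stable. A local analogue is the loss of roundness found by Andrews \cite{An} for curves moving by small powers of their curvature.

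Two questions remain open. Theorem \ref{T3} shows that the exponent in Theorem \ref{T2} cannot exceed $1/2$; we expect $1/2$ to be the optimal exponent, but we do not prove it. Also, Theorem \ref{T1} does not describe the profile of a neck at the moment it pinches.

Theorem \ref{T2} rests on a Brunn--Minkowski inequality for the flow. Averaging a smooth uniformly convex body over rotations of angle $\alpha$ prolongs its life by $O(\alpha^2)$. If the body collapsed onto a segment, the average would gain at least $c\alpha^{1+s}$, which is impossible as $s<1$. Theorem \ref{T3} is proved by an improvement of flatness, in the spirit of \cite{CRS}. The nonlocal diffusion acts at the scale $(T-t)^{1/(1+s)}$, much smaller than the scale $(T-t)^{1/2}$ of a quadratic profile, so such a profile persists until extinction.

The paper has the following structure:
\begin{itemize}
\item Section \ref{S2} collects the facts on viscosity solutions that we use;
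\item Section \ref{S3} contains barriers for thin sets;
\item Sections \ref{S4}, \ref{S5} and \ref{S6} prove Theorems \ref{T1}, \ref{T2} and \ref{T3} respectively.
\end{itemize}

\section{Viscosity solutions and curvature formulas}\label{S2}

Set $m:=n-1$ and $\beta:=1+s$. Balls $B_r(x)$ lie in $\R^m$. The \emph{fibre} of $E$ over $x$ is $\{x_n:(x,x_n)\in E\}$. A \emph{convex body} is a compact convex set with nonempty interior.

Given a compact set $E$, let $u$ be the viscosity solution \cite{Im} of the level set equation whose initial datum is the signed distance from $\partial E$, positive inside and truncated at $\pm1$. We put
\[
E_t:=\{u(\cdot,t)\ge0\},\qquad E_t^\circ:=\{u(\cdot,t)>0\}.
\]
The \emph{track} $\{(X,t):X\in E_t\}$ is compact, and $T(E)$ is the last time at which $E_t\ne\varnothing$.

The following facts are standard \cite{Im,CMP}. The flow is an order preserving semigroup which commutes with rigid motions, and $(\lambda E)_{\lambda^\beta t}=\lambda E_t$. If $F\subset\operatorname{int}E$, then $F_t\subset E_t^\circ$. Half-spaces are stationary, and a ball of radius $\rho$ has extinction time $c\rho^\beta$. The slab $\{|x_n|\le a\}$ has curvature $c_*a^{-s}$, so $\gamma=\beta c_*$ and
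\begin{equation}\label{slab}
E\subset\{|x_n|\le a\}\quad\Longrightarrow\quad E_t\subset\{|x_n|^\beta\le a^\beta-\gamma t\}.
\end{equation}
If $E$ is convex, then so is $E_t$, by \cite[Section 4]{CNR}. Comparison with half-spaces then shows that $E_t$ is nonincreasing in $t$.

We say that a function $\varphi$, smooth near $(X,t)$ with $t>0$, \emph{touches} a family $(F_t)$ at $(X,t)$ if $X\in F_t$, $\varphi(X,t)=0$, $\nabla\varphi(X,t)\ne0$, and $\varphi\ge0$ on the track of $(F_t)$ near $(X,t)$.

\begin{prop}[{\cite[Definition 2 and Theorem 2]{Im}}]\label{visc}
\ 
\begin{enumerate}
\item If $\varphi$ touches $(E_t)$ at $(X,t)$, then
\begin{equation}\label{sub}
\partial_t\varphi+|\nabla\varphi|\,H_{E_t}(X)\le0\qquad\text{at }(X,t).
\end{equation}
\item If $X\notin E_t^\circ$, $\varphi(X,t)=0$, $\nabla\varphi(X,t)\neq0$ and $\{\varphi>0\}\subset\{u>0\}$ near $(X,t)$, then the reverse inequality holds with $E_t^\circ$ in place of $E_t$.
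\item Let $(F_t)_{0\le t<t_*}$ have a bounded, relatively closed track, with $F_0\subset E$. Assume that each $X\in F_t$, $t>0$, has distance $O(\eps)$ from $F_{t-\eps}$, and that \eqref{sub} holds for $F_t$ whenever $\varphi$ touches $(F_t)$. Then $F_t\subset E_t$.
\end{enumerate}
\end{prop}

Here (1) and (2) are the viscosity inequalities for the characteristic functions, with the test function used only in a ball whose radius is sent to zero. In (1) the principal value exists in $(-\infty,+\infty]$. Part (3) is the comparison principle for $\chi_{F_t}-1$; the distance condition takes care of test functions with vanishing gradient.

We use two formulas for the curvature. Let $E$ be convex with an outer normal $\nu$ at $X$, and let $\rho_E(\theta):=\max\{\rho:X-\rho\theta\in E\}$. Comparing $E$ with its supporting half-space in polar coordinates, we get
\begin{equation}\label{chord}
H_E(X)=\frac2s\int_{\{|\theta|=1,\ \theta\cdot\nu>0\}}\rho_E(\theta)^{-s}\,d\theta .
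\end{equation}
Such chord integrals are familiar in convex geometry, see \cite{LXYZ}. For a slab, \eqref{chord} gives $c_*=\frac{2^{1-s}}s\int_{\theta_n>0}\theta_n^s\,d\theta$.

Next, let $E$ have fibres $[-f_-(x),f_+(x)]$, and put $f_\pm:=0$ where the fibre is empty. Set
\[
h:=\tfrac12(f_++f_-),\qquad k(z,\zeta):=(|z|^2+\zeta^2)^{-(m+\beta)/2}.
\]
Suppose that $h(x)>0$ and that $f_\pm$ are twice differentiable at $x$. Let $H_\pm(x)$ be the curvature at $(x,\pm f_\pm(x))$. Comparing $E$ with the slab which has the same fibre over $x$, and writing $z=y-x$, we get
\begin{equation}\label{graph}
H_\pm(x)=\frac{c_*}{h(x)^{s}}-2\PV\!\int_{\R^m}\!\Big[\int_0^{f_\pm(y)-f_\pm(x)}\!\!k(z,\zeta)\,d\zeta+\int_0^{f_\mp(y)-f_\mp(x)}\!\!k(z,2h(x)+\zeta)\,d\zeta\Big]dy .
\end{equation}

\section{Barriers for thin sets}\label{S3}

The aim of this section is to show that the fibres of a slowly varying set evolve almost independently. We start with an asymptotically exact variant of the estimate for perturbed strips in \cite{CSV}.

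\begin{lem}\label{strip}
Let $h\ge0$ be $\mu$-Lipschitz with $\mu\le1/2$. Let $h(x)>0$ and $|D^2h|\le\mu/h(x)$ in $B_{h(x)}(x)$. Then $\{|y_n|\le h(y)\}$ has curvature $(c_*+O(\mu))h(x)^{-s}$ at $(x,\pm h(x))$.
\end{lem}

\begin{proof}
By scaling, let $h(x)=1$. For $|z|\ge1$ both inner integrals in \eqref{graph} are at most $\mu|z|^{1-m-\beta}$ in absolute value. For $|z|\le1$ the second is $O(\mu)$, while the first, added to its value at $-z$, is $O(\mu|z|^{2-m-\beta})$. These bounds are integrable because $1<\beta<2$.
\end{proof}

Let $\cE(R,a):=\{|x|^2/R^2+x_n^2/a^2\le1\}$.

\begin{lem}\label{ell}
For $\delta\in(0,1)$ there is $C=C(n,s,\delta)$ with the following property. If $R\ge C$, $a\in[\delta,2]$ and $E\supset\cE(R,a)$, then $E_t\supset\cE(R/C,a(t))$ as long as $a(t)\ge\delta$, where $a(t)^\beta=a^\beta-(\gamma+C/R)t$.
\end{lem}

\begin{proof}
Let $R(t):=R\,(a(t)/a)^N$, with $N\geq1$ to be chosen, and write
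\[
F_t:=\cE(R(t),a(t))=\{\varphi\ge0\},\qquad\varphi=1-X\cdot A(t)X .
\]
We have $R(t)\ge R/C$ and $\eps:=a(t)/R(t)\le2(2/\delta)^N/R\le1$ if $C$ is large. At $X\in\partial F_t$ the chords are $\rho(\theta)=2|AX|\,(\theta\cdot\nu)/(\theta\cdot A\theta)$. Moreover $|AX|\le1/a(t)$ and $\theta\cdot A\theta\le(|\theta_n|+\eps)^2/a(t)^2$. So \eqref{chord} gives
\[
|\nabla\varphi|H_{F_t}(X)\le\frac{2J}{a(t)^{\beta}},\qquad J:=\frac{2^{1-s}}s\int_{\theta\cdot\nu>0}(|\theta_n|+\eps)^{2s}(\theta\cdot\nu)^{-s}\,d\theta .
\]
Always $J\le C_1=C_1(n,s)$. Put $\zeta:=|x_n|/a(t)$. If $\zeta^2\ge1/2$, then $\nu$ is within $\eps$ of $\pm e_n$, so $|\theta_n|\le\theta\cdot\nu+\eps$. As $(\theta\cdot\nu)^{s-1}$ and $(\theta\cdot\nu)^{-s}$ are integrable, in this case $J\le c_*+C_1\eps$, after enlarging $C_1$. On the other hand,
\[
-\partial_t\varphi=\frac{2}{a(t)^\beta}\Big(c_*+\frac{C}{\beta R}\Big)\big(N(1-\zeta^2)+\zeta^2\big).
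\]
Choose $N\ge2C_1/c_*$, and then $C$ so large that $C/(\beta R)\ge C_1\eps$. Then \eqref{sub} holds for $F_t$ in both cases, and Proposition \ref{visc}(3) applies.
\end{proof}

\begin{prop}\label{fibre}
For every $\eps>0$ there is $R=R(n,s,\eps)$ such that the following holds for all compact $E\subset\{|x_n|\le4\}$, $x_0\in\R^m$, $a\in[0,2]$ and $t\ge0$.
\begin{enumerate}
\item If the fibres of $E$ over $B_R(x_0)$ contain $[-a,a]$, then the fibre of $E_t$ over $x_0$ contains $\{|x_n|^\beta\le a^\beta-\gamma t-\eps\}$.
\item If the fibres of $E$ over $B_R(x_0)$ lie in $[-a,a]$, then the fibre of $E_t$ over $x_0$ lies in $\{|x_n|^\beta\le a^\beta-\gamma t+\eps\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $x_0=0$ and $\eps<1$. Part (1) follows from Lemma \ref{ell} with $\delta^\beta=\eps/2$.

For (2), fix a smooth $\psi:\R^m\to[0,1]$ with $\psi(0)=0$ and $\psi=1$ outside $B_1$. For small $\delta>0$ set
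\[
\Psi(X,t):=(|x_n|+\delta)^\beta-(a+\delta)^\beta-25\,\psi(x/R)+(\gamma-\delta)t .
\]
Then $\Psi(\cdot,0)\le0$ on $E$. Suppose that $\Psi$ attains its maximum $\Psi_*$ over the track at $(X,t)$ with $t>0$, say with $x_n\ge0$. Then $\Psi_*-\Psi$, with $|x_n|$ replaced by $x_n$, touches $(E_t)$. So \eqref{sub} gives
\begin{equation}\label{contra}
\beta(x_n+\delta)^sH_{E_t}(X)\le\gamma-\delta .
\end{equation}
Solving $\Psi\le\Psi_*$ for $|y_n|$ and taking the positive part, we find $h\ge0$ with $E_t\subset\{|y_n|\le h(y)\}$ and $h(x)=x_n\le4$. This function is $\mu$-Lipschitz, with $\mu=C_\delta/R$, and $|D^2h|\le C_\delta/R^2$ where $h>0$.

If $x_n=0$, then $E_t$ lies in the thin cone $\{|y_n|\le\mu|y-x|\}$, so $H_{E_t}(X)=+\infty$. If $x_n>0$, Lemma \ref{strip} gives $H_{E_t}(X)\ge(c_*-C\mu)x_n^{-s}$. For large $R$ both cases contradict \eqref{contra}.

Hence $\Psi\le0$ on the track. Over $x=0$ this implies $t\le C$ and $|x_n|^\beta\le a^\beta-\gamma t+C\delta$.
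\end{proof}

\section{Neckpinch}\label{S4}

\begin{proof}[Proof of Theorem \ref{T1}]
After a dilation we may assume that $K\subset B_{1/4}$ and $\eps<1/4$. Fix a smooth planar convex body $P\subset[-2,2]\times[-1,1]$ which contains $[-1,1]^2$ and is symmetric about both axes. Let $\psi:\R^m\to[0,1]$ be smooth, equal to $1$ near $K$, supported within distance $\eps/4$ of $K$, and even if $K=-K$. Define
\[
G:=\{((|x|-R)_+,x_n)\in P\},\qquad E:=G\cup\{|x|\le R,\ |x_n|\le1+\delta\psi(x/R)\}.
\]
Fix $\delta\le\eps/2$ with $\delta\sup|\nabla\psi|<1$, so that $E$ is strictly star-shaped. For large $R$ the $C^j$ bound holds.

At boundary points with $|x|\le R$, Lemma \ref{strip} and the inclusion $E\subset\{|y_n|\le1+\delta\psi(y/R)\}$ give $H_E>0$. At the other boundary points $H_E\ge H_G-CR^{-\beta}$. There $H_G\ge c(n,s)>0$ by \eqref{chord}, since chords with $|\theta_n|\ge1/2$ have length at most $4$. This proves (1).

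Let $2\eta:=(1+\delta)^\beta-1$ and $\gamma t_*:=1+\eta$. We apply Proposition \ref{fibre} with tolerance $\eta/2$, taking $R$ much larger than the radius it provides. If $x_0\in RK$, part (1) with $a=1+\delta$ gives $(x_0,0)\in E_{t_*}$. If $\operatorname{dist}(x_0/R,K)\ge\eps/2$, part (2) with $a=1$ shows that the fibre over $x_0$ is empty for all $t\ge t_*$. Since $|x_n|\le2$ on $E_t$, this proves (2).
\end{proof}

\section{Convex sets shrink to a point}\label{S5}

For a convex body $E$, let
\[
\cK(E):=\{(X,\sigma):\sigma\ge0,\ X\in E_{\sigma^\beta}\},
\]
so that $\cK(\lambda E)=\lambda\cK(E)$. The convexity of $\cK(E)$, proved next, is the nonlocal counterpart of the root concavity of the arrival time of the classical flow, see \cite{ES,BL}. The proof follows the envelope method of \cite{ALL}.

\begin{prop}\label{BM}
For convex bodies $E^1,E^2$ we have $\cK(E^1)+\cK(E^2)\subset\cK(E^1+E^2)$. In particular $\cK(E)$ is convex.
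\end{prop}

\begin{proof}
Let $F_{\sigma^\beta}$ be the slice of $\cK(E^1)+\cK(E^2)$ at height $\sigma$. This family is nonincreasing and starts from $E^1+E^2$. Suppose that $\varphi$, written in the variables $(X,\sigma)$, touches it at $(X,\sigma)=(X_1,\sigma_1)+(X_2,\sigma_2)$, with $(X_i,\sigma_i)\in\cK(E^i)$. Put $V:=-\partial_\sigma\varphi/|\nabla\varphi|$.

The vector $\nu=-\nabla\varphi/|\nabla\varphi|$ is an outer normal to $U_i:=E^i_{\sigma_i^\beta}$ at $X_i$. Let $H_i$ be the curvature of $U_i$ at $X_i$. If $\sigma_i>0$, a translate of $\varphi$ touches the flow of $E^i$, and \eqref{sub} gives $0<\beta\sigma_i^sH_i\le V$. Thus
\[
H_i^{-1/s}\ge\sigma_i(\beta/V)^{1/s},
\]
and this is trivially true if $\sigma_i=0$. Now $\rho_{U_1+U_2}\ge\rho_{U_1}+\rho_{U_2}$. By \eqref{chord} and the reverse Minkowski inequality for the exponent $-s$,
\[
H_{U_1+U_2}(X)^{-1/s}\ge H_1^{-1/s}+H_2^{-1/s}\ge\sigma(\beta/V)^{1/s}.
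\]
As $U_1+U_2\subset F_{\sigma^\beta}$, we obtain $\beta\sigma^sH_{F_{\sigma^\beta}}(X)\le V$, which is \eqref{sub}. Proposition \ref{visc}(3) gives the inclusion. Taking $E^1=E^2$, we see that the closed set $\cK(E)$ is midpoint convex.
\end{proof}

In particular $E_t$ is a convex body for $t<T$, and the functions $f_\pm(x,t)$ describing its fibres are concave in $(x,t^{1/\beta})$ on the projection of $\cK(E)$.

\begin{lem}\label{speed}
Let $E$ be a convex body.
\begin{enumerate}
\item The curvature $H_{E_t}(X)$, $X\in\partial E_t$, is bounded for $t$ in compact subsets of $(0,T)$. If $|e|=1$ and $0\le V<H_{E_t}(X)$, then $X+\eps Ve\in E_{t-\eps}$ for small $\eps>0$.
\item At almost every $(x,t)$ with nonempty fibre, $f_\pm$ are twice differentiable and $\partial_tf_\pm=-\sqrt{1+|\nabla f_\pm|^2}\,H_\pm$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The function $v(Y):=\max\{\sigma:(Y,\sigma)\in\cK(E)\}$ is concave on $E$. The point $X$ is interior to $E$, since otherwise a stationary half-space would violate \eqref{sub}. By continuity $v(X)=t^{1/\beta}$. Every supergradient $\xi$ of $v$ at $X$ satisfies $|\xi|\ge(T^{1/\beta}-t^{1/\beta})/\operatorname{diam}E$, and $v(X)+\xi\cdot(Y-X)-t'^{1/\beta}$ touches the flow at $(Y,t')=(X,t)$. Hence
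\[
|\xi|\,H_{E_t}(X)\le\beta^{-1}t^{-s/\beta}.
\]
This bounds the curvature. It also gives $v(X+\eps Ve)\ge v(X)-\eps V\max|\xi|-o(\eps)\ge(t-\eps)^{1/\beta}$.

(2) Place the origin inside $E$. For $\lambda<1$ the flow of $\lambda E$ lies in $\{u>0\}$, so $\{u>0\}$ contains the interior of the track. Thus $E_t^\circ=\operatorname{int}E_t$ for $0<t<T$. By Alexandrov's theorem $f_\pm$ are twice differentiable almost everywhere. At such points we apply Proposition \ref{visc}(1),(2) to paraboloids touching from the two sides.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Constants may depend on $E$. Place the origin in the interior of $E_{3T/4}$.

\emph{Step 1: averaging over a rotation.} Let $A$ be a skew matrix with $\|A\|\le1$, and let $O:=e^{\alpha A}$ with $\alpha>0$ small. We claim that
\begin{equation}\label{rot}
\tfrac12\big(OE_{T/2}+O^{-1}E_{T/2}\big)\subset(1+C\alpha^2)E_{T/2}.
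\end{equation}
For $T/4\le t<3T/4$ and a large constant $N$, set
\[
\eta(t):=\frac{N\alpha^2}{t-T/4+\alpha},\qquad F_t:=\frac{1-\eta(t)}2\big(OE_t+O^{-1}E_t\big).
\]
Here $\alpha$ is small in terms of $N$, so that $\eta\le1/2$. It suffices to show that $F_t\subset E_t$.

Let $X=\frac{1-\eta}2(OP+O^{-1}P')\in F_t\setminus E_t$, with $P,P'\in E_t$. Then
\[
X=(1-\eta)\tfrac{P+P'}2+O(\alpha|P-P'|+\alpha^2),
\]
while $E_t$ contains the $c\eta$-neighbourhood of $(1-\eta)E_t$. Since $\eta\ge cN\alpha^2$, for large $N$ we get
\begin{equation}\label{far}
|P-P'|\ge c\eta/\alpha\ge c'N\alpha .
\end{equation}
At $t=T/4$ we have $\eta/\alpha=N$, so \eqref{far} is impossible. Hence $F_{T/4}\subset E_{T/4}$.

We now apply Proposition \ref{visc}(3) to $E_t\cup F_t$. The distance condition is clear, and \eqref{sub} holds at points of $E_t$. So let $\varphi$ touch at a point $X\in F_t\setminus E_t$ as above. Then $\nu=-\nabla\varphi/|\nabla\varphi|$ is an outer normal at $0$ to both $U:=O(E_t-P)$ and $U':=O^{-1}(E_t-P')$. Let $\bar H\le C$ be the mean of $H_{E_t}(P)$ and $H_{E_t}(P')$. For $0\le V<\bar H$ and small $\eps$, Lemma \ref{speed}(1) gives
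\[
(1-\eta(t-\eps))\Big(\frac{X}{1-\eta(t)}+\eps V\nu\Big)\in F_{t-\eps}.
\]
Evaluating $\varphi$ at these points, we find
\begin{equation}\label{vel}
-\partial_t\varphi/|\nabla\varphi|\ge\bar H-C\eta-C|\eta'|.
\end{equation}

On the other hand, $\rho\mapsto\rho^{-s}$ is uniformly convex on bounded intervals. So \eqref{chord} yields
\[
H_{F_t}(X)\le(1-\eta)^{-s}\Big(\bar H-c\int(\rho_U-\rho_{U'})^2\,d\theta\Big).
\]
To bound the integral from below we compare barycentres:
\[
|E_t|\,\big(P-P'+O(\alpha)\big)=\int_{U'}Y\,dY-\int_UY\,dY=\frac1{n+1}\int\big(\rho_U^{n+1}-\rho_{U'}^{n+1}\big)\,\theta\,d\theta .
\]
By \eqref{far}, for large $N$ this gives $\|\rho_U-\rho_{U'}\|_{L^2}\ge c\eta/\alpha$. Therefore
\[
H_{F_t}(X)\le\bar H+C\eta-c\eta^2/\alpha^2 .
\]
Since $\eta+|\eta'|\le C\eta^2/(N\alpha^2)$, this and \eqref{vel} imply \eqref{sub} for large $N$. This proves \eqref{rot}.

\emph{Step 2: comparing extinction times.} Let $A_1,\dots,A_J$ be a basis of the skew matrices, of norm $1$, and let $O_i:=e^{\alpha A_i}$. For a convex set $U$ write
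\[
\mathcal A(U):=\frac1{2J}\sum_{i=1}^J(O_iU+O_i^{-1}U).
\]
By \eqref{rot}, $T(\mathcal A(E_{T/2}))\le T/2+C\alpha^2$. By Proposition \ref{BM}, for $T/2\le t\le T$ the flow of $\mathcal A(E_{T/2})$ contains $\mathcal A(E_t)$ at time $t-T/2$.

The set $E_t$ contains a segment of length $d:=\operatorname{diam}E_t$, with some direction $e$. So $\mathcal A(E_t)$ contains a translate of the symmetric convex set whose support function, at a unit vector $\xi$, is
\[
\frac d{4J}\sum_i\big(|\xi\cdot O_ie|+|\xi\cdot O_i^{-1}e|\big)\ge cd\Big(|\xi\cdot e|+\alpha\sum_i|\xi\cdot A_ie|-C\alpha^2\Big)\ge c'\alpha d .
\]
Here we used that $e,A_1e,\dots,A_Je$ span $\R^n$. Thus $\mathcal A(E_t)$ contains a ball of radius $c\alpha d$, and
\[
t-T/2+c(\alpha d)^\beta\le T/2+C\alpha^2 .
\]
For $t<T$ close to $T$, the choice $\alpha=\sqrt{T-t}$ gives $d\le C(T-t)^{1/\beta-1/2}$, as claimed. Since the sets are nested, $E_T$ is a point.
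\end{proof}

\section{Non-round points}\label{S6}

Fix $p:=2+s/4$ and $M\ge2$. For a convex body with fibres $[-f_-,f_+]$, we write $w:=h^\beta$ and $g:=\frac12(f_+-f_-)$. Thus $g(x)$ is the midpoint of the fibre over $x$.

\begin{definition}
Let $q$ be a quadratic form on $\R^m$, $\ell>0$ and $Q:=q/\ell^2$. A convex body $E$ is an \emph{$(\ell,q)$-pancake} if $E\subset\{|x_n|\le1+1/\ell\}$ and
\begin{equation}\label{pan}
\big|w(x)-(1-Q(x))_+\big|\le M\ell^{-p}(1+|x|)^p\qquad\text{for all }x\in\R^m .
\end{equation}
\end{definition}

We always assume that $\ell$ is large and that
\begin{equation}\label{nondeg}
M^{-1}|x|^2\le q(x)\le M|x|^2 .
\end{equation}
The constants $c_0,C_0$ depend only on $n,s,M$. The symbol $o(1)$ refers to $\ell\to\infty$, uniformly over all pancakes.

By \eqref{pan} we can fix $c_0$ such that $Q\le1/2\le w$ in $B_{2c_0\ell}$ and $w\le1-c_0^2/(2M)$ on $\partial B_{c_0\ell}$. Since $h$ is concave on the projection of $E$, it follows that $E\subset\{|x|\le C_0\ell\}$. Since $f_\pm=2h-f_\mp$,
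\begin{equation}\label{init}
1-f_\pm\le C_0\big(|x|^2/\ell^2+1/\ell\big)\quad\text{and}\quad|g|\le C_0\big(|x|^2/\ell^2+1/\ell\big)\qquad\text{in }B_{2c_0\ell}.
\end{equation}
Being concave and bounded, $f_\pm$ are $C_0/\ell$-Lipschitz in $B_{3c_0\ell/2}$. So we may apply Proposition \ref{fibre} to $E-g(x)e_n$. For $|x|\le c_0\ell$ and $t\ge0$, the fibre of $E_t$ over $x$ lies between the two intervals
\begin{equation}\label{ode}
\big\{x_n:\ |x_n-g(x)|^\beta\le w(x)-\gamma t\mp o(1)\big\}.
\end{equation}

We also record a stability property. If $\lambda^{-1}E\subset E'\subset\lambda E$ with $1\le\lambda\le2$, then $\lambda^{-1}h(\lambda x)\le h'(x)\le\lambda h(x/\lambda)$, where $h'$ is the function $h$ of $E'$. Hence, if $E$ satisfies \eqref{pan} with a constant $M'\le M$, then $E'$ satisfies it with the constant
\begin{equation}\label{dil}
M'+C_0(\lambda-1)\ell^p .
\end{equation}

The main step is that a pancake evolves into a flatter pancake.

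\begin{prop}\label{step}
There are $\vartheta\in(0,1/4)$, $\ell_0$ and $C$, depending only on $n,s,M$, with the following property. Let $E$ be an $(\ell,q)$-pancake satisfying \eqref{nondeg}, with $\ell\ge\ell_0$, and let $\gamma t_1=1-\vartheta^\beta$. Then $\hat r^{-1}O(E_{t_1}-Y)$ is an $(\hat\ell,\hat q)$-pancake, for some $\hat r>0$, $Y\in\R^n$, rotation $O$ and form $\hat q$ with
\[
\hat\ell=\hat r^{-\frac{1-s}2}\ell,\qquad|\hat r-\vartheta|\le C/\ell,\qquad|Y|+\|\hat q-q\|\le C\ell^{2-p},\qquad\|O-I\|\le C\ell^{-3/2}.
\]
\end{prop}

\begin{proof}
The number $\vartheta$ is chosen in Step 5. The constants $c,C$ and the threshold $\ell_0$ may depend on $\vartheta$, but $C_0$ does not. From now on $f_\pm,h,w$ refer to $E_t$. Set
\[
r=r(t):=(1-\gamma t)^{1/\beta},\qquad\Lambda(x):=|x|+\sqrt\ell,\qquad\omega(x):=\min\{1,\Lambda(x)^2/\ell^2\}.
\]

\emph{Step 1: a priori bounds.} Let $r(t_2)=\vartheta/2$, so that $t_2>t_1$. By \eqref{init}, $E\supset\cE(c\ell,1-C/\ell)$. Lemma \ref{ell} and \eqref{slab} give
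\[
\cE(c\ell,\,r-C/\ell)\subset E_t\subset\{|x_n|\le r+C/\ell\}\qquad\text{for }t\le t_2 .
\]
Hence there is $L$, equal to a small constant times $\ell$, with $2L\le c_0\ell$ and
\begin{equation}\label{A1}
|f_\pm-r|\le C\omega\ \text{ in }\R^m,\qquad f_\pm\ge\vartheta/4\ \text{ in }B_{21L}.
\end{equation}
We use the concavity of $f_\pm$ in $B_{\Lambda(x)}(x)$, its concavity and monotonicity in $t^{1/\beta}$, and Lemma \ref{speed}(2). Almost everywhere in $B_{10L}\times(0,t_1)$ they give
\begin{equation}\label{A2}
|\nabla f_\pm|\le C\Lambda/\ell^2,\qquad0\le H_\pm\le|\partial_tf_\pm|\le Ct^{-s/\beta}.
\end{equation}
The curvature of a convex set at $X$ is the integral of $|Z|^{-n-s}$ over those $Z$ for which both $X+Z$ and $X-Z$ lie outside the set. Restricting to $Z=(z,\zeta)$ with $|z|\le1$, we get
\begin{equation}\label{A3}
\int_{B_1}\frac{|f_\pm(x+z)+f_\pm(x-z)-2f_\pm(x)|}{|z|^{m+\beta}}\,dz\le CH_\pm(x)\le Ct^{-s/\beta}\qquad\text{a.e. in }B_{9L}.
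\end{equation}

\emph{Step 2: linearization.} Define
\[
\cL_tv(x):=\PV\int_{\R^m}\kappa_t(y-x)\big(v(y)-v(x)\big)\,dy,\qquad\kappa_t(z):=2k(z,0)+2k(z,2r).
\]
We claim that there is a function $c_1(t)=O(\ell^{-\beta})$ such that, almost everywhere in $B_{2L}\times(0,t_1)$,
\begin{equation}\label{lin}
|\partial_tw+\gamma-\cL_tw-c_1(t)|\le Ct^{-s/\beta}\ell^{-2-s/2}(1+|x|)^2 .
\end{equation}

For pairs $a=(a_+,a_-)$ and $b=(b_+,b_-)$, with means $\bar a$ and $\bar b$, let $I(z,a,b):=I_1+I_2+I_3$, where
\begin{align*}
I_1&:=\beta\bar a^s\sum_\pm\int_0^{b_\pm-a_\pm}\big[k(z,\zeta)-k(z,0)\big]\,d\zeta,\\
I_2&:=\beta\bar a^s\sum_\pm\int_0^{b_\pm-a_\pm}\big[k(z,2\bar a+\zeta)-k(z,2r)\big]\,d\zeta,\\
I_3&:=\kappa_t(z)\big[\beta\bar a^s(\bar b-\bar a)-(\bar b^\beta-\bar a^\beta)\big].
\end{align*}
Fix $x\in B_{2L}$, and write $\Lambda=\Lambda(x)$, $\mu:=\Lambda/\ell^2$ and $f=(f_+,f_-)$. Lemma \ref{speed}(2), \eqref{graph} and \eqref{A2} give
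\[
\partial_tw+\gamma-\cL_tw=\PV\int_{\R^m}I\big(y-x,f(x),f(y)\big)\,dy+O(\mu^2t^{-s/\beta}).
\]

First let $|y|\le4\Lambda\le9L$ and $z=y-x$. Then $|f(y)-f(x)|\le C\mu|z|$, and by \eqref{A1}
\[
|I_2|\le C\mu|z|\,\Lambda^2\ell^{-2}(1+|z|)^{-m-\beta-2},\qquad|I_3|\le C\mu^2|z|^{2-m-\beta}.
\]
The integrand of $I_1$ is even in $\zeta$ and is $O(\mu^2|z|^{-m-\beta})$. For $|z|\ge1$ this gives $|I_1|\le C\mu^3|z|^{-m-s}$. For $|z|\le1$ we pair $z$ with $-z$ and use \eqref{A3}. Altogether this region contributes $O(t^{-s/\beta}\Lambda^3\ell^{-4})$.

Now let $|y|>4\Lambda$, so that $\omega(x)\le\omega(y)\le C\min\{1,|y|^2/\ell^2\}$. Take $b=f(y)$, let $a$ lie on the segment from $(r,r)$ to $f(x)$, and let $z$ lie on the segment from $y$ to $y-x$. All of $a_\pm,b_\pm$ are within $C\omega(y)$ of $r$, and $I$ vanishes to second order when they all equal $r$. More precisely, the definitions give
\[
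|I|+|y|\,|\nabla_zI|\le C\omega(y)^2|y|^{-m-\beta},\qquad|\nabla_aI|\le C\omega(y)|y|^{-m-\beta}.
\]
So replacing $I(y-x,f(x),f(y))$ by $I(y,(r,r),f(y))$ changes the integral over this region by at most
\[
C\int_{|y|>4\Lambda}\Big(\frac{|x|\,\omega(y)^2}{|y|^{m+\beta+1}}+\frac{\omega(x)\,\omega(y)}{|y|^{m+\beta}}\Big)dy\le C\big(|x|\ell^{-1-\beta}+\Lambda^2\ell^{-2-\beta}\big).
\]
Finally, put
\[
c_1(t):=\int_{|y|>4\sqrt\ell}I\big(y,(r,r),f(y)\big)\,dy .
\]
The bound on $|I|$ holds in this whole range. It shows that $c_1=O(\ell^{-\beta})$, and that the part $4\sqrt\ell<|y|\le4\Lambda$ contributes $O(\Lambda^3\ell^{-4})$. Since $|x|\le C\ell$, each of $\Lambda^3\ell^{-4}$, $|x|\ell^{-1-\beta}$ and $\Lambda^2\ell^{-2-\beta}$ is at most $C\ell^{-2-s/2}(1+|x|)^2$. This proves \eqref{lin}.

\emph{Step 3: localization.} Let $\chi$ be a smooth cutoff at scale $L$, equal to $1$ in $B_L$ and supported in $B_{2L}$. Set $\tilde w:=w-r^\beta$ and $v:=\chi(\tilde w+Q)$. Then
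\begin{gather*}
\Phi:=\partial_tv-\cL_tv=\chi\,(\partial_tw+\gamma-\cL_tw)+\Gamma-\cL_t(\chi Q),\\
\Gamma(x):=\PV\int\kappa_t(y-x)\big(\chi(x)-\chi(y)\big)\tilde w(y)\,dy .
\end{gather*}
The function $\tilde w$ is bounded, and it is $C/\ell$-Lipschitz in $B_{10L}$. Writing $\tilde w(y)=\tilde w(x)+(\tilde w(y)-\tilde w(x))$, we get $|\Gamma|\le C\ell^{-\beta}$ in $\R^m$. In $B_{L/2}$ the integral is nonsingular and $|\nabla\Gamma|\le C\ell^{-1-\beta}$. So $|\Gamma(x)-\Gamma(0)|\le C\ell^{-1-\beta}|x|$ for all $x$.

The functions $\cL_t(\chi Q)$ and $c_1\chi$ are $C\ell^{-1-\beta}$-Lipschitz, by scaling. With \eqref{lin} and \eqref{pan} we conclude that, in all of $\R^m$ and for some function $c_2(t)$,
\begin{equation}\label{force}
|\Phi-c_2(t)|\le Ct^{-s/\beta}\ell^{-2-s/2}(1+|x|)^2,\qquad|v(x,0)|\le M\ell^{-p}(1+|x|)^p .
\end{equation}

\emph{Step 4: the linear flow.} The kernel $k(\cdot,\zeta)$ is a constant multiple of the mixture of the heat kernels of $e^{S\Delta}$ with weight $e^{-\zeta^2/4S}S^{-1-\beta/2}dS$. So $\cL_t$ has Fourier symbol $-\phi_t(|\xi|^2)$, where
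\[
\phi_t(\lambda)=c_{n,s}\int_0^\infty(1-e^{-\lambda S})(1+e^{-r^2/S})\,S^{-1-\beta/2}\,dS .
\]
This is comparable to $\lambda^{\beta/2}$, with constants depending only on $n,s$. By Bernstein's theorem, $\exp(-\int_t^{t_1}\phi_{t'}\,dt')$ is the Laplace transform of a probability measure $\pi_t$.

Note that $1/2\le\gamma t_1\le1$. We use the identities
\[
S^b=c_b\int_0^\infty(1-e^{-\lambda S})\lambda^{-1-b}\,d\lambda\quad(0<b<1),\qquad S^{-3/2}=c\int_0^\infty e^{-\lambda S}\lambda^{1/2}\,d\lambda .
\]
Since $1<p-1<\beta$, they give
\begin{equation}\label{mom}
\int S^{(p-1)/2}\,d\pi_t\le C_0,\qquad\int S^{-3/2}\,d\pi_0\le C_0 .
\end{equation}
The function $v$ has compact support, and by \eqref{A2} and \eqref{A3} its equation holds in the sense of distributions. Taking Fourier transforms, we obtain
\[
v(\cdot,t_1)=\int e^{S\Delta}v(\cdot,0)\,d\pi_0(S)+\int_0^{t_1}\!\!\int e^{S\Delta}\Phi(\cdot,t)\,d\pi_t(S)\,dt .
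\]
We estimate both terms by the elementary implication
\begin{equation}\label{heat}
|\psi|\le(1+|x|)^b\quad\Longrightarrow\quad|D^je^{S\Delta}\psi(x)|\le C_0S^{-j/2}(1+|x|+\sqrt S)^b,
\end{equation}
used for $j\le3$ and $b\in\{2,p\}$.

Let $b=2$. Using \eqref{heat} with $j=0$ if $\sqrt S\le1+|x|$, and with $j=1$ otherwise, we get
\[
|e^{S\Delta}\psi(x)-e^{S\Delta}\psi(0)|\le C_0(1+\sqrt S)(1+|x|)^2 .
\]
By \eqref{force} and \eqref{mom}, the term with $\Phi$ is therefore a constant plus $O(\ell^{-2-s/2}(1+|x|)^2)$.

Let $b=p$. By \eqref{heat}, the first and second derivatives of $e^{S\Delta}\psi$ at $0$ are bounded by $C_0(S^{-1}+S^{(p-1)/2})$. The remainder of the second order Taylor expansion at $0$ is at most $C_0(1+S^{-3/2})|x|^p$. To see this, use \eqref{heat} with $j=3$ if $|x|\le\max\{1,\sqrt S\}$, and otherwise estimate the function and its Taylor polynomial separately. All these bounds are $\pi_0$-integrable, by \eqref{mom}.

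Since $w=\vartheta^\beta-Q+v$ in $B_L$ at time $t_1$, we have shown that
\begin{equation}\label{inner}
|w(x,t_1)-\Pi(x)|\le C_0\ell^{-p}|x|^p+C\ell^{-2-s/2}(1+|x|)^2\qquad\text{in }B_L .
\end{equation}
Here $\Pi$ is a quadratic polynomial whose nonconstant coefficients differ from those of $-Q$ by at most $C_0\ell^{-p}$. Completing the square, we write
\[
\Pi(x)=\hat r^\beta-\ell^{-2}\hat q(x-\hat x),\qquad\|\hat q-q\|+|\hat x|\le C_0\ell^{2-p}.
\]
By \eqref{A1} and \eqref{inner} at $\hat x$, we have $|\hat r-\vartheta|\le C/\ell$.

\emph{Step 5: renormalization.} We claim that, for large $\ell$,
\begin{equation}\label{glob}
|w(x,t_1)-\Pi_+(x)|\le C_0\ell^{-p}(\vartheta+|x-\hat x|)^p\qquad\text{for all }x\in\R^m,
\end{equation}
where $\Pi_+:=\max\{\Pi,0\}$. In $B_L$ this follows from \eqref{inner}, because $p<2+s/2$. For $L\le|x|\le c_0\ell$, \eqref{ode} and \eqref{pan} bound the left side by $M\ell^{-p}(1+|x|)^p+o(1)$, and $o(1)\le(L/\ell)^p$. For $|x|\ge c_0\ell$ it suffices to note that $0\le w,\Pi_+\le2$.

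At time $t_1$, \eqref{glob} shows that $w<w(\hat x)$ on $\partial B_{\sqrt\ell}(\hat x)$. So the concave function $h$ attains its maximum at some $x_*\in B_{\sqrt\ell}(\hat x)$, and $h(x_*)\le\hat r+C\ell^{-p/2}$. At $x_*$ the functions $f_+$ and $f_-$ have opposite supergradients $\pm\xi$, and $|\xi|\le C\ell^{-3/2}$ by \eqref{A2}. Hence $E_{t_1}$ lies between two parallel hyperplanes of slope $\xi$, at distance at most $2h(x_*)$.

Let $Y$ be the point over $\hat x$ on the middle hyperplane. Its height is $O(1/\ell)$, by \eqref{A1}. Let $O$ be the rotation, of angle $\alpha=O(\ell^{-3/2})$, which makes the hyperplanes horizontal. Put $\hat E:=\hat r^{-1}(E_{t_1}-Y)$. Since $p>2$, we have $O\hat E\subset\{|x_n|\le1+1/\hat\ell\}$ for large $\ell$.

Rescaling \eqref{glob}, we see that $\hat E$ satisfies \eqref{pan} for $(\hat\ell,\hat q)$, with $M$ replaced by
\[
C_0\,\hat r^{\,p-\beta-p(2-\beta)/2}=C_0\,\hat r^{\,\beta(p-2)/2}.
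\]
We now fix $\vartheta$ so small that this number is at most $1$ for $\hat r\le2\vartheta$.

It remains to account for $O$. Say that it acts in the $(x_1,x_n)$-plane. Then it is the composition of the linear map
\[
B:(x_1,x_n)\mapsto(x_1\cos\alpha+x_n\sin\alpha,\ x_n/\cos\alpha)
\]
with the vertical shear $(x_1,x_n)\mapsto(x_1,x_n-x_1\tan\alpha)$, which does not change the length of fibres. As $\cE(c\ell,c)\subset\hat E\subset\cE(C\ell,C)$, we have $\lambda^{-1}\hat E\subset B\hat E\subset\lambda\hat E$ with
\[
\lambda-1\le C(\alpha^2+|\alpha|/\ell)\le C\ell^{-5/2}.
\]
Since $p<5/2$, \eqref{dil} shows that $O\hat E$ satisfies \eqref{pan} with constant $1+o(1)\le M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
For the body $D$ we have $w=1-q+O(|x|^3)$ near $0$, with $q$ positive definite. Choose $M$ so large that
\[
2M^{-1}|x|^2\le q\le\tfrac M2|x|^2,\qquad|w-(1-q)_+|\le\tfrac M2|x|^p\quad\text{in }\R^m .
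\]
By \eqref{dil}, every convex body $E$ close enough to $D^\ell$ is an $(\ell,q)$-pancake.

We iterate Proposition \ref{step}. This gives times $T_j$, radii $r_j$, points $Y_j$ and rotations $O_j$ such that
\[
P_j:=r_j^{-1}O_j(E_{T_j}-Y_j)
\]
is an $(\ell_j,q_j)$-pancake. Here $r_0=1$, $r_{j+1}/r_j=\vartheta+O(1/\ell_j)\le1/2$, and $\ell_j=\ell\,r_j^{-(1-s)/2}$. The numbers $\ell_j$ grow geometrically. So, for large $\ell$, condition \eqref{nondeg} persists and $q_j$ converges to a positive definite form $q_\infty$.

Likewise $Y_j$ and $O_j$ converge, and after a rigid motion their limits are $0$ and $I$. Then $|Y_j|=o(r_j)$ and $\|O_j-I\|\le C\ell_j^{-3/2}$. Since $\operatorname{diam}P_j\le C\ell_j$, the rigid motion taking $P_j$ to $r_j^{-1}E_{T_j}$ moves the points of $P_j$ by $o(1)$ as $j\to\infty$.

By \eqref{slab}, $T_j\to T$. Summing the identities $\gamma(T_{j+1}-T_j)=r_j^\beta-r_{j+1}^\beta+O(r_j^\beta/\ell_j)$, we get
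\[
\gamma(T-T_j)=(1+o(1))\,r_j^\beta .
\]

Fix a small $\delta_0>0$. For $t$ close to $T$, let $j$ be the largest index with $\delta:=\gamma(T-t)/r_j^\beta\le\delta_0$. Then $\delta\ge c\delta_0$, and $j\to\infty$ as $t\uparrow T$. We apply \eqref{ode} to $P_j$ at the time $(t-T_j)/r_j^\beta=(1-\delta+o(1))/\gamma$, in the variables
\[
x=\ell_j\delta^{1/2}y,\qquad x_n=\delta^{1/\beta}y_n .
\]
By \eqref{pan} and \eqref{init}, the fibres over $|y|\le\sqrt{2M}$ lie between the intervals
\[
\Big\{|y_n-\tilde g(y)|^\beta\le1-q_j(y)\mp\big(C\delta_0^{(p-2)/2}+o(1)\big)\Big\},\qquad\text{where }|\tilde g|\le C\delta_0^{s/\beta}+o(1).
\]
They are empty for $|y|=\sqrt{2M}$, hence by convexity for all larger $|y|$.

Since $r_j\ell_j=\ell r_j^{\beta/2}$, in the original scale these variables are
\[
y=\frac{x}{\ell\,(\gamma(T-t))^{1/2}},\qquad y_n=\frac{x_n}{(\gamma(T-t))^{1/\beta}},
\]
up to an error $o(1)$ due to the rigid motion. Letting $t\uparrow T$ and then $\delta_0\to0$, we conclude that in the variables $(y,y_n)$ the sets $E_t$ converge to $\{|y_n|^\beta+q_\infty(y)\le1\}$. This is the assertion, with $Q_\infty=q_\infty/\ell^2$.
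\end{proof}

\end{document}
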